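# Stability of constant-coefficient evolution equations in $\ell^p$ and $L^p$: the theorems of Thomée and Kreiss in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the translation-invariant systems of difference equations on $\mathbb Z^d$ with analytic symbol, and of differential equations on $\mathbb R^d$, whose solutions stay bounded in $\ell^p$ or $L^p$, for $1<p<\infty$ and $p\ne2$. The criterion does not depend on $p$. For scalar equations we also settle $p=1,\infty$, extending Thomée's 1965 theorem to all dimensions. We show that the $\ell^1$ norms of convolution powers are bounded, grow between two powers of $\log n$, or grow at least like a power of $n$.

## 1. Introduction

Abadias, González-Camus, Miana and Pozo [1] describe the large-time $\ell^p$ behaviour of the heat equation on $\mathbb Z$, and ask about higher differences and self-similarity. We study the underlying question: which lattice evolutions behave in this way, and which remain bounded at all?

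Let $A(\xi)=\sum_{x\in\mathbb Z^d}\phi(x)e^{ix\cdot\xi}$ be a real-analytic $N\times N$ matrix function, and let $Tf=\phi*f$. Call $T$ *stable on $\ell^p$* if $\sup_n\|T^n\|_{\ell^p\to\ell^p}<\infty$. This setting includes explicit and implicit difference schemes. It also includes finite-range equations $\partial_tu=-Lu$, through $T=e^{-L}$.

Similarly, call a matrix polynomial $P(\xi)$ *stable on $L^p$* if the operators $e^{-tP(D)}$, $t>0$, are uniformly bounded on $L^p(\mathbb R^d)$. The Cauchy problem $\partial_tu+P(D)u=0$ is well posed in $L^p$ exactly when $P+\omega$ is stable for some real $\omega$.

### Previous results

- For $p=2$, stability means that $A(\xi)^n$, or $e^{-tP(\xi)}$, is uniformly bounded. The Kreiss matrix theorem [14] characterizes this.
- For $d=N=1$, Thomée [18] characterized stability on $\ell^\infty$, equivalently on $\ell^1$. The same condition governs every $p\neq2$; see [4]. Serdyukova [16] treated one-dimensional systems in the maximum norm.
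- For $d\ge2$, Fedoryuk [6] and Randles and Saloff-Coste [15] gave sufficient conditions for $\ell^1$ stability. The general problem is Question (iv) of [15]. The recent sharp estimates of Alves, Randles and Valdovinos [2] keep the hypothesis of [15] that every maximum point of $|A|$ is of "positive homogeneous type". Heiberg [10] found a two-dimensional example with logarithmic growth.
- For differential equations, Hörmander [11] and Brenner [3] found obstructions when $p\ne2$. In particular, a symmetric hyperbolic system is well posed in $L^p$, $p\neq 2$, if and only if its coefficient matrices commute [3].

To my knowledge, no general necessary and sufficient condition was known for any $d\ge2$ and $p\ne2$, even for $N=1$.

### New results

A *gauge* on $(0,\infty)\times\mathbb R^q$ is a nonempty finite sum of products
$$\sigma^k|\ell_1(\eta)|\cdots|\ell_j(\eta)|,\qquad j,k\ge0,$$
where the $\ell_i$ are nonzero real affine functions.

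**Definition.** A function $F(\sigma,\eta)$ is *rectilinear* if $|F|\asymp S_1/S_2$ for two gauges $S_1,S_2$, for all $\sigma>0$ and all $\eta$ off the hyperplanes $\ell_i=0$ involved. It is *rectilinear at $\eta_0$* if this holds for $(\sigma,\eta)$ near $(0,\eta_0)$. For functions of $\eta$ alone, $\sigma$ can be omitted.

Lemma 1 gives an equivalent test on Taylor coefficients. From now on $z=\sigma+i\tau$.

**Theorem A.** Let $1<p<\infty$, $p\ne2$, and $\eta=(\tau,\xi)\in\mathbb R^{1+d}$.

1. $T$ is stable on $\ell^p$ if and only if it is stable on $\ell^2$ and $\det(I-e^{-z}A(\xi))$ is rectilinear at every point.
2. $P$ is stable on $L^p$ if and only if it is stable on $L^2$ and $\det(z+P(\xi))$ is rectilinear.

In particular, stability or well-posedness for one $p\ne2$ implies it for all $1<p<\infty$.

Now let $N=1$ and write $a=A$. Assume $|a|\le1$, since otherwise $T$ is stable for no $p$. Exclude the trivial case where $T$ is a unimodular multiple of a shift. At each point $\xi_0$ of $\Omega=\{|a|=1\}\subset\mathbb T^d$, write
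$$a(\xi_0+\xi)=a(\xi_0)e^{i\alpha\cdot\xi-P(\xi)},\qquad \alpha\in\mathbb R^d,\quad P(\xi)=O(|\xi|^2).\tag{1}$$
Then $P\not\equiv0$ and $\operatorname{Re}P\ge0$. We call $\xi_0$

- *tame* if $\operatorname{Re}P\asymp|P|$ near $0$ and $P$ is rectilinear at $0$;
- *parabolic* if, in suitable linear coordinates $u$, we have $\operatorname{Re}P\asymp|P|\asymp u_1^{2m_1}+\dots+u_r^{2m_r}$ near $0$, for some $r\le d$ and positive integers $m_j$.

Let $\phi^{(n)}$ be the $n$th convolution power of $\phi$, and let $K_n=\|\phi^{(n)}\|_1$.

**Theorem B.** Exactly one of the following holds.

1. Every point of $\Omega$ is parabolic. Then $K_n$ is bounded, and $T$ is stable for $1\le p\le\infty$.
2. Every point of $\Omega$ is tame, but some point is not parabolic. Then $\log n\lesssim K_n\lesssim(\log n)^C$ for large $n$, and $T$ is stable exactly for $1<p<\infty$.
3. Some point of $\Omega$ is not tame. Then $K_n\gtrsim n^c$ for some $c>0$, and $T$ is stable only for $p=2$.

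The proof also shows that the hypothesis of [2, 15] is *necessary* for $\ell^1$ stability when $\Omega$ is finite.

All three cases occur on $\mathbb Z^2$ with $0\le a\le1$ and $\Omega=\{0\}$. With $s_j=\sin^2(\xi_j/2)$, take $1-a$ to be, respectively,
$$\tfrac12(s_1+s_2^2),\qquad \tfrac13(s_1s_2+s_1^3+s_2^3),\qquad \tfrac16\big((\sin\xi_2-s_1)^2+s_1^3+s_2^3\big).$$

**Theorem C.** For a scalar polynomial $P$, the problem $\partial_tu+P(D)u=0$ is well posed in $L^1(\mathbb R^d)$ if and only if, in suitable linear coordinates,
$$P(\xi)=i\alpha\cdot\xi+\sum_{\beta_1/2m_1+\dots+\beta_r/2m_r\le1}c_\beta\,\xi_1^{\beta_1}\cdots\xi_r^{\beta_r}.$$
Here $\alpha\in\mathbb R^d$, $0\le r\le d$, the $m_j$ are positive integers, and the sum of the terms with equality has positive real part on $\mathbb R^r\setminus\{0\}$.

Thus stability alone forces the large-time behaviour found in [1].

**Corollary D.** Let $a(0)=1$ and $|a|<1$ elsewhere on $\mathbb T^d$. Then $T$ is stable on $\ell^1$ if and only if it is asymptotically self-similar in the following sense. There are $\alpha\in\mathbb R^d$, a Schwartz function $H$, and a diagonalizable matrix $E$ with eigenvalues $1/2m_j$ and trace $\mu$, such that
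$$n^{\mu(1-1/p)}\Big\|T^nf-\Big(\sum_x f(x)\Big)\,n^{-\mu}H\big(n^{-E^\top}(\cdot-n\alpha)\big)\Big\|_p\longrightarrow0$$
for all $f\in\ell^1$ and $1\le p\le\infty$. In that case every $k$th order finite difference of $\phi^{(n)}$ has $\ell^p$ norm $O(n^{-\mu(1-1/p)-k/2m})$, where $m=\max m_j$.

The new point in Corollary D is that nothing is assumed about the Taylor expansion of $a$. For the heat equation on $\mathbb Z$, the last estimate is the rate conjectured in [1, §7.2].

We do not characterize $L^1$ stability of *systems*, which the determinant does not detect. For $d\geq2$, the $L^2$-stable symbols $|\xi|^2I-\xi\xi^\top$ and $\operatorname{diag}(0,|\xi|^2,\dots,|\xi|^2)$ have the same characteristic polynomial, but only the second is stable on $L^1$.

## 2. Standard tools

Let $M_p$ denote the Fourier multipliers of $L^p(\mathbb R^q)$. Matrices are treated entrywise. Since $M_p=M_{p'}$, **we take $1\le p<2$ in all multiplier arguments**. We use the following facts; see [4, 5, 9].

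**(M1)** $M_p$ is a Banach algebra, and $\|m\|_\infty\le\|m\|_{M_p}\le\|m\|_{M_1}$. The space $M_1$ consists of the Fourier transforms of finite measures. The norm is unchanged by complex conjugation, invertible affine changes of variable, adding dummy variables, and multiplication by $e^{i\ell}$ with $\ell$ real affine. Norm bounds pass to almost everywhere limits.

**(M2)** (de Leeuw) Restricting a continuous multiplier to an affine subspace does not increase its norm.

**(M3)** (Marcinkiewicz) Write $\mathbb R_*=\mathbb R\setminus\{0\}$, and call products of the operators $u_j\partial_{u_j}$ *Euler derivatives*. If $m$ is smooth on $\mathbb R_*^q$ and its Euler derivatives of orders $0,\dots,q$ are bounded by $K$, then $\|m\|_{M_p}\le CK(p-1)^{-C}$ for $1<p<2$, where $C=C(q)$.

**(M4)** (Transference) Fix $\chi\in C_c^\infty(\mathbb R^d)$ whose $2\pi\mathbb Z^d$-translates sum to $1$. For a smooth periodic symbol $a$ with convolution operator $T_a$,
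$$\|a\|_{M_p}\le\|T_a\|_{\ell^p\to\ell^p}\le C\|\chi a\|_{M_p},$$
with $C$ independent of $p$.

We also use van der Corput's lemma and its consequence for curves [17, Ch. VIII]: if $\gamma',\dots,\gamma^{(q)}$ are everywhere independent in $\mathbb R^q$, a smooth compactly supported measure $\nu$ on $\gamma$ satisfies $|\hat\nu(x)|\lesssim(1+|x|)^{-1/q}$.

## 3. Rectilinear functions

We treat two cases together.

- In the *global case*, $F\not\equiv0$ is a polynomial in $(\sigma,\eta)$.
- In the *local case*, $F\not\equiv0$ is analytic near $(0,\eta_0)$, and all estimates are meant near that point.

Always $\sigma>0$. A *frame* $B$ is a system of affine coordinates $u$ on $\mathbb R^q$, centred at $\eta_0$ in the local case. Put $y=(\sigma,u)$ and write
$$F=\sum c_\beta y^\beta,\qquad F^*=F_B^*=\sum|c_\beta y^\beta|.$$

A *weight* is a vector $w=(w_0,\dots,w_q)\in\mathbb R^{q+1}$ with $w_1,\dots,w_q$ distinct and nonzero. In the local case we also require all $w_j>0$. Let $\kappa=\min\{w\cdot\beta:c_\beta\ne0\}$ be the *order* of $F$, and let $s^wy=(s^{w_j}y_j)_j$. The *initial form* of $F$ is the polynomial
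$$F_w(y)=\sum_{w\cdot\beta=\kappa}c_\beta y^\beta=\lim_{s\downarrow0}s^{-\kappa}F(s^wy).$$

Globally, let $\mathcal E$ be the set of exponents occurring in $F$. Locally, let it be the set of coordinatewise minimal ones, which is finite by Dickson's lemma. Then
$$F=\sum_{\beta\in\mathcal E}y^\beta h_\beta(y),\qquad h_\beta(0)=c_\beta,\tag{2}$$
where $h_\beta$ is analytic, and constant in the global case. Hence $F^*\asymp\sum_{\mathcal E}|y^\beta|$, and every Euler derivative of $F$ is $O(F^*)$.

The relation between initial forms and lower bounds is classical in a fixed coordinate system [8]. We need a version in which the frame varies.

**Lemma 1.** The following are equivalent.

- **(R)** $F$ is rectilinear (at $\eta_0$, in the local case).
- **(N)** For every frame and weight, $F_w$ has no zero in $(0,\infty)\times\mathbb R_*^q$.
- **(C)** There are finitely many frames $B_j$ such that $|F|\gtrsim\min_jF^*_{B_j}$.

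*Proof.* (C)⇒(R). Since $|F|\le F_B^*$ in every frame, (C) gives $|F|\asymp(\sum_j1/F^*_{B_j})^{-1}$. Each $F^*_{B_j}$ is comparable to a gauge.

(R)⇒(N). The numbers $0,w_1,\dots,w_q$ are distinct. So for a nonzero affine $\ell$ and $u\in\mathbb R_*^q$, the quantity $|\ell(s^{w_1}u_1,\dots,s^{w_q}u_q)|$ is comparable as $s\downarrow0$ to a power of $s$, with exponent independent of $u$. The same is then true of $|F(s^wy)|$ for $y\in(0,\infty)\times\mathbb R_*^q$. For generic $y$ the exponent is $\kappa$. Hence $F_w(y)\ne0$ for all these $y$.

(N)⇒(C). Suppose (C) fails. Consider the sets $\{|F|<\varepsilon F_B^*\}$, for all frames $B$ and all $\varepsilon>0$. In the local case, intersect them with arbitrarily small neighbourhoods of $(0,\eta_0)$. Their finite intersections are nonempty and open. So some ultrafilter contains all of them, together with every set $\{\ell(\eta)\ne0\}$, where $\ell$ is a nonzero affine function. We take limits along this ultrafilter.

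Construct a frame as follows. Start with $r=\eta$, and perform these steps for $j=1,\dots,q$.

1. If $r$ has a finite limit, subtract that limit from $r$. Now $|r|\to0$ or $|r|\to\infty$.
2. Put $e_j=\lim r/|r|$ and $u_j=r\cdot e_j$.
3. Replace $r$ by $r-u_je_j$.

In step 2, $r$ is a nonconstant affine function of $\eta$, so it is nonzero on a set of the ultrafilter. The $e_j$ are orthonormal, so $u$ is a frame. It is centred at $\eta_0$ in the local case. By construction,
$$u_j>0,\qquad u_j\to0\text{ or }\infty,\qquad u_{j+1}/u_j\to0,\qquad F/F^*\to0.$$
Choose a sequence of points $y$ with these properties, and with $y\to0$ in the local case.

After passing to a subsequence, there is $\beta^0\in\mathcal E$ such that $y^{\beta-\beta^0}\to\lambda_\beta\in[0,1]$ for every $\beta\in\mathcal E$. Let $W$ be the span of the vectors $\beta-\beta^0$ with $\lambda_\beta>0$. Decompose
$$(-\log y_j)_j=x'+x'',\qquad x'\in W,\quad x''\in W^\perp.$$
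Then $x'$ converges to some $x^0$. The point $y^0=(e^{-x^0_j})_j$ satisfies $(y^0)^{\beta-\beta^0}=\lambda_\beta$ whenever $\lambda_\beta>0$.

Since $x'$ is bounded, $w=x''$ is a weight far enough along the sequence. Moreover $w\cdot(\beta-\beta^0)$ is zero when $\lambda_\beta>0$, and eventually positive when $\lambda_\beta=0$. Fix such a $w$. By (2) and (N),
$$\frac{F(y)}{y^{\beta^0}}\longrightarrow\sum_{\mathcal E}c_\beta\lambda_\beta=\frac{F_w(y^0)}{(y^0)^{\beta^0}}\ne0.$$
But $F^*\asymp y^{\beta^0}$ along the sequence, contradicting $F/F^*\to0$. ∎

**Lemma 2.** Let $F$ be rectilinear. Let $G$ be a polynomial (an analytic germ, in the local case) with $|G|\lesssim|F|$. Then
$$\|\psi\, G(\sigma,\cdot)/F(\sigma,\cdot)\|_{M_p}\le C(p-1)^{-C},\qquad 1<p<2,$$
uniformly in $\sigma$. Globally, $\psi=1$. Locally, $\sigma$ is small and $\psi$ is any fixed smooth function supported sufficiently near $\eta_0$.

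*Proof.* We first show that $G^*\lesssim F^*$ in each frame. Let $G_0$ be the sum of the terms of $G$ with exponents in $\mathcal E(G)$. Equivalence of norms on a finite-dimensional space of polynomials gives
$$G^*(y)\lesssim\max_{v\in[1/2,1]^{q+1}}|G_0(v_0y_0,\dots,v_qy_q)|.$$
Globally $G_0=G$, so the right side is $O(F^*)$. Locally it is $O(F^*+|y|G^*)$, and the last term can be absorbed.

Take the frames $B_j$ from (C), and put $V_j=\sum_{\mathcal E(F)}y^{2\beta}$ in the frame $B_j$. All Euler derivatives of $|F|^2/V_j$ and $G\bar F/V_j$ in this frame are bounded. Choose a smooth $\varphi$ that vanishes near $0$ and equals $1$ on $[c,\infty)$. Then
$$\rho_j=\varphi(|F|^2/V_j)\qquad\text{and}\qquad \rho_j\frac GF=\frac{G\bar F}{V_j}\cdot\frac{\varphi(|F|^2/V_j)}{|F|^2/V_j}$$
satisfy (M3) in the frame $B_j$, uniformly in $\sigma$. If $c$ is small, (C) gives $\prod_j(1-\rho_j)=0$ almost everywhere. Therefore
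$$\frac GF=\sum_j\rho_j\frac GF\prod_{i<j}(1-\rho_i),$$
and (M1) finishes the proof. In the local case, multiply the identity by $\psi$, and each factor by a cutoff equal to $1$ on $\operatorname{supp}\psi$. ∎

## 4. The Kakeya obstruction

Call a family of multipliers *square-bounded* if, for some $K$,
$$\Big\|\Big(\sum|m_j(D)f_j|^2\Big)^{1/2}\Big\|_p\le K\Big\|\Big(\sum|f_j|^2\Big)^{1/2}\Big\|_p$$
for all finite choices of $m_j$ in the family and $f_j\in L^p$.

By the Marcinkiewicz–Zygmund theorem, a single multiplier $m$ satisfies this with $K=\|m\|_{M_p}$. Modulating the $f_j$ shows that the family of all translates of $m$ does too. The inequality is preserved by a common invertible affine change of variable. By Fatou's lemma, it also passes to almost everywhere limits.

This is Meyer's argument in Fefferman's paper [7]. Kenig and Tomas [13] applied such arguments to symbols without jumps. The next lemma is in their spirit, and uses Keich's form of the Besicovitch construction [12].

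**Lemma 3.** Let $q\ge2$, and let $g$ be a nonconstant bounded rational function on $\mathbb R$. The family $\{g(u_1+ru_2):r\in\mathbb R\}$ is not square-bounded.

*Proof.* By testing on tensor products we may assume $q=2$. Partial fractions give $g=g(\infty)+\hat k$, where $k\in L^1$ is nonzero and analytic on each open half-line. After a reflection, assume $k\not\equiv0$ on $(0,\infty)$. Put $h(x)=\overline{k(2-x)}\,1_{[0,1]}(x)$. Then $k*h$ is continuous and $(k*h)(2)>0$.

For $\epsilon\in\{0,1\}^L$, define
$$l_\epsilon(x)=\sum_{i=1}^L\epsilon_i2^{-i}(x-i/L),\qquad f_\epsilon(x,y)=h(x)\,1_{[0,2^{-L})}(y-l_\epsilon(x)).$$
If $(j-1)/L\le x\le j/L$, the terms with $i>j$ contribute a number in $[-3\cdot2^{-j}/L,0]$. So the union of the supports has vertical section at $x$ of measure at most $2^j(3\cdot2^{-j}/L+2^{-L})$. Its area is therefore at most $5/L$. Since $\sum\|f_\epsilon\|_2^2=\|h\|_2^2$, Hölder's inequality gives
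$$\Big\|\Big(\sum|f_\epsilon|^2\Big)^{1/2}\Big\|_p\le(5/L)^{1/p-1/2}\|h\|_2\longrightarrow0.$$

Apply to $f_\epsilon$ the multiplier whose parameter $r$ is the slope of $l_\epsilon$. For $x\ge2$ the result is
$$(k*h)(x)\,1_{[0,2^{-L})}(y-l_\epsilon(x)).$$
For such $x$, the numbers $c_i=2^{-i}(x-i/L)$ satisfy $c_i\ge2c_{i+1}$ and $c_L\ge2^{-L}$. Their subset sums are $2^{-L}$-separated, so these strips are disjoint. The square function of the outputs thus has norm at least $\|k*h\|_{L^p[2,3]}>0$, for every $L$. ∎

Call a real-analytic function $F$ on $(0,\infty)\times\mathbb R^q$ *admissible* if there is $K$ such that, for every $\sigma>0$,
$$F(\sigma,\cdot)\not\equiv0\qquad\text{and}\qquad\|\sigma\partial_\sigma F/F\|_{M_p(\mathbb R^q)}\le K.$$
Then $|\sigma\partial_\sigma F|\le K|F|$ everywhere. By Gronwall's inequality,
$$\text{for each }\eta,\quad F(\cdot,\eta)\text{ vanishes identically or has no positive zero.}\tag{3}$$

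A *blow-up* of $F$ is a nonzero polynomial that is a pointwise limit, together with its $\sigma$-derivative, of functions $c_jF(r_j\sigma,L_j\eta)$. Here $r_j>0$ and the $L_j$ are invertible affine maps. A blow-up of an admissible function inherits the differential inequality, and hence (3). By (M1) it is again admissible.

**Proposition 4.** Let $Q=\sum_k\sigma^kQ_k(\eta)$ be an admissible polynomial. Let $\gamma:\mathbb R\to\mathbb R^q$ be analytic, with $\gamma',\dots,\gamma^{(q)}$ everywhere independent. If the lowest nonzero coefficient $Q_k$ vanishes identically on $\gamma$, then all the coefficients do.

*Proof.* Suppose not. Let $m_k$ be the minimum over $s$ of the order of vanishing of $Q_k$ at $\gamma(s)$, with $m_k=\infty$ if $Q_k\equiv0$. Let $l$ be the least index with $m_l=0$, and put
$$\theta=\min_{k<l}\frac{m_k}{l-k}\in(0,\infty).$$
As $\varepsilon\downarrow0$, Taylor's formula shows that $\varepsilon^{-l\theta}Q(\varepsilon^\theta\sigma,\gamma(s)+\varepsilon\eta)$ tends to
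$$G_s(\sigma,\eta)=Q_l(\gamma(s))\sigma^l+\sum_{\substack{k<l\\ m_k=(l-k)\theta}}\sigma^kH_{k,s}(\eta),\qquad H_{k,s}(\eta)=\frac{(\eta\cdot\nabla)^{m_k}Q_k(\gamma(s))}{m_k!}.$$

Restrict $s$ to an open interval on which $Q_l(\gamma(s))\ne0$ and these $H_{k,s}$ are nonzero polynomials. Then $G_s$ depends on $\eta$. By (3), it has no zero with $\sigma>0$.

For each fixed $\sigma$, the family $g_s=\sigma\partial_\sigma G_s/G_s$ is square-bounded. Indeed, for each $\varepsilon$ the corresponding quotients before the limit are translates of a single multiplier of norm at most $K$.

Differentiating the identities $(\eta\cdot\nabla)^{m_k-1}Q_k(\gamma(s))=0$ in $s$ gives
$$\partial_{\gamma'(s)}G_s=0,$$
where $\partial_v$ denotes a directional derivative in $\eta$.

*Claim. If $v(s)$ is smooth and nonvanishing, and $\partial_{v(s)}G_s=0$ for all $s$, then $\partial_{v'(s)}G_s=0$ for all $s$.*

Suppose this fails at $s_0$. Then $v=v(s_0)$ and $v'=v'(s_0)$ are independent. The polynomial $G_{s_0}(\cdot,\eta)$ is determined by its logarithmic derivative, because its leading coefficient does not depend on $\eta$. So we can fix $\sigma$ and $\eta_1$ for which
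$$g(t)=g_{s_0}(\eta_1+tv')$$
is nonconstant. It is a bounded rational function.

Make the invertible change of variable
$$\eta=\eta_1+u_1v'+\varepsilon^{-1}u_2v+\varepsilon\zeta,$$
where $\zeta$ ranges over a complement of $\operatorname{span}(v,v')$. For $r\in\mathbb R$, the function $g_{s_0-\varepsilon r}$ is constant along $v(s_0-\varepsilon r)$. Hence
$$g_{s_0-\varepsilon r}(\eta)=g_{s_0-\varepsilon r}\Big(\eta_1+u_1v'+u_2\frac{v(s_0)-v(s_0-\varepsilon r)}{\varepsilon}+\varepsilon\zeta\Big)\longrightarrow g(u_1+ru_2).$$
The limit family is square-bounded, contrary to Lemma 3. This proves the claim.

By induction, $G_s$ is constant in each of the directions $\gamma'(s),\dots,\gamma^{(q)}(s)$. So it does not depend on $\eta$, a contradiction. ∎

We will apply this to the curves
$$\gamma(s)=(e^{w_1s}u_1,\dots,e^{w_qs}u_q),\qquad u\in\mathbb R_*^q.\tag{4}$$
Their first $q$ derivatives are independent by the Vandermonde determinant, since the $w_j$ are distinct and nonzero.

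**Proposition 5.** Let $F$ be admissible. If $F$ is a polynomial monic in $\sigma$, it is rectilinear. If $F$ extends analytically to $(0,\eta_0)$ and $F(\cdot,\eta_0)\not\equiv0$, it is rectilinear at $\eta_0$.

*Proof.* We verify (N). Fix a frame and $w_1,\dots,w_q$, and write $F=\sum\sigma^kF_k(u)$. Let $\kappa_k$ and $Q_k$ be the order and initial form of $F_k$. Then $F_w=\sum\sigma^kQ_k$, summed over the indices $k$ that minimize $kw_0+\kappa_k$. Each $F_w$ is a blow-up of $F$, so it is admissible.

Start with $w_0$ very negative in the global case, or small and positive in the local case. The minimizing index is then unique, and its $Q_k$ is a nonzero constant. As $w_0$ increases, the minimizer changes at finitely many values. At each such value, the largest minimizer is the old one and the smallest is the new one.

Suppose the old coefficient has no zero in $\mathbb R_*^q$. If the new coefficient had such a zero, weighted homogeneity would make it vanish on a curve (4). Proposition 4, applied to $F_w$ at this value of $w_0$, would make the old coefficient vanish there too.

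By induction, every $F_w$ has a coefficient with no zero in $\mathbb R_*^q$. Now (3), applied to $F_w$, gives (N). ∎

## 5. Proof of Theorem A

Let $F$ be the determinant in the statement.

**Necessity.** Stability for $p$ implies stability for $2$, by (M1) and (M4). In particular $F\ne0$ when $\sigma>0$. In the two settings we have, respectively,
$$\frac{\sigma\partial_\sigma F}{F}=\sigma\sum_{n\ge1}e^{-nz}\operatorname{tr}A(\xi)^n,\qquad \frac{\sigma\partial_\sigma F}{F}=\sigma\int_0^\infty e^{-tz}\operatorname{tr}e^{-tP(\xi)}\,dt.$$
These are bounded in $M_p(\mathbb R^{1+d})$, uniformly in $\sigma$. So $F$ is admissible, and Proposition 5 applies.

**Sufficiency.** Let $R=(I-e^{-z}A)^{-1}$ or $R=(z+P)^{-1}$. Write $R=G/F$, where $G$ is the adjugate matrix. In the lattice setting we first work near a point $(0,\tau_0,\xi_0)$. In the differential setting we work globally and put $\tau_0=0$. Stability for $p=2$ gives
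$$\|R\|\lesssim1/\sigma.\tag{5}$$

*Step 1: improving (5).* List the affine functions that occur in the gauges for $F$ and depend on $\tau$, and add $\tau-\tau_0$ to the list. Normalize them as $\ell_j=\tau+\lambda_j(\xi)$, and put $\delta=\min_j|\ell_j|$. We claim that
$$\|R\|\lesssim1/(\sigma+\delta).\tag{6}$$

By (5) and continuity, it suffices to treat points with $\delta>\sigma$ that lie off all the hyperplanes. Fix $\xi$. The functions $F$ and $G$ are polynomials of degree at most $N$ in $z$, or in $e^{-z}$ in the lattice setting, where $\delta$ is small. By Lagrange interpolation, the maximum of such a function on the disc of radius $\delta$ about $z$ is at most a constant times its maximum on any segment of length $\delta/2$ in that disc.

Along the segment $z+i[0,\delta/2]$, each $|\ell_j|$ changes by a factor of at most $2$. Rectilinearity gives $|F|\asymp|F(z)|$ there. Hence $|F|\lesssim|F(z)|$ on the whole disc. By (5), $\|G\|\lesssim|F(z)|/\delta$ on the segment $z+[\delta/2,\delta]$. Interpolating again gives the same bound at $z$, which proves (6).

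*Step 2: a bounded multiplier.* Define $Y$ by
$$R^2=Y\sum_j\frac1{\sigma^2+\ell_j^2}.$$
By (6), $Y$ is bounded. Its entries are quotients with the rectilinear denominator $F^2\sum_j\prod_{i\ne j}(\sigma^2+\ell_i^2)$. Lemma 2 gives
$$\|\psi Y(\sigma,\cdot)\|_{M_p(\mathbb R^{1+d})}\le C(p-1)^{-C}.$$
This multiplier is continuous for $\sigma>0$.

*Step 3: inversion.* Take $\sigma=1/t$, and substitute $r=\ell_j$ in the $j$th term:
$$\int_{\mathbb R}e^{tz}\psi R^2\,d\tau=e\sum_je^{-it\lambda_j(\xi)}\int_{\mathbb R}\frac{e^{itr}}{\sigma^2+r^2}\,(\psi Y)(\sigma,r-\lambda_j(\xi),\xi)\,dr.$$
By (M1) and (M2), the $M_p(\mathbb R^d)$ norm of this function is at most $Ct(p-1)^{-C}$.

In the differential setting $\psi=1$, and the left side equals $2\pi t\,e^{-tP}$. This proves stability.

In the lattice setting, take $\chi(\xi)$ as in (M4), and let $\chi_0(\tau)$ be its one-dimensional analogue. Since $R^2=\sum_{n\ge0}(n+1)e^{-nz}A^n$,
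$$2\pi(n+1)\chi A^n=\int_{\mathbb R}e^{nz}\chi_0\chi R^2\,d\tau.$$
By compactness, $\chi_0\chi$ is a finite sum of cutoffs $\psi$ to which the local estimate applies for large $t=n$. Now (M4) gives
$$\sup_n\|T^n\|_{\ell^p\to\ell^p}\le C(p-1)^{-C},\qquad1<p<2.\tag{7}$$
This completes the proof. ∎

## 6. Proof of Theorem B

In this section and the next, frames and weights refer only to $\xi\in\mathbb R^d$. The *Newton polyhedron* of a function is the convex hull of its exponents, plus $[0,\infty)^d$ in the local case. Each vertex monomial is the initial form for an open set of weights. The arithmetic–geometric mean inequality gives
$$F^*\asymp\sum_{\beta\text{ a vertex}}|u^\beta|.\tag{8}$$

The following lemma is standard.

**Lemma 6.** If $J$ is a real nonaffine polynomial, there is $\chi\in C_c^\infty$ with $\|\chi e^{-itJ}\|_{M_p}\gtrsim t^{1/p-1/2}$ for $t\ge1$.

*Proof.* Choose $\chi\ne0$ supported in a ball where some $\partial_v^2J$ does not vanish. The kernel $k_t$ of $\chi e^{-itJ}$ has constant $L^2$ norm, and $\|k_t\|_\infty\lesssim t^{-1/2}$ by van der Corput's lemma. Now use $\|k_t\|_2^2\le\|k_t\|_p^p\|k_t\|_\infty^{2-p}$ and $\|k_t\|_p\lesssim\|\chi e^{-itJ}\|_{M_p}$. ∎

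**Lemma 7.** A point $\xi_0\in\Omega$ is tame if and only if $\operatorname{Re}P_w>0$ on $\mathbb R_*^d$ for every frame and weight. In that case all vertices have even coordinates.

*Proof.* If $\xi_0$ is tame, the inequality $|P|\lesssim\operatorname{Re}P$ passes to initial forms, and (N) gives positivity.

Conversely, positivity implies (N) for both $P$ and $\operatorname{Re}P$. It also implies that each vertex monomial of $P$ has even exponents and a coefficient with positive real part. By (8), $P_B^*\asymp(\operatorname{Re}P)_B^*$ in every frame. Condition (C) for $\operatorname{Re}P$ now gives $\operatorname{Re}P\gtrsim|P|$. ∎

For $\xi_0\in\Omega$, put $b(\xi)=a(\xi_0+\xi)a(\xi_0)^{-1}e^{-i\alpha\cdot\xi}$. Then $b=e^{-P}$ near $0$, $|b|\le1$, and $\|b^n\|_{M_1}=K_n$.

### Case 1: all points are parabolic

By (M4) and a partition of unity, it suffices to bound $\|\psi a^n\|_{M_1}$ for cutoffs $\psi$ with small support. Away from $\Omega$, each derivative of $\psi a^n$ decays exponentially in $n$, so its $M_1$ norm does too.

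At a parabolic point, put $E=\operatorname{diag}(1/2m_1,\dots,1/2m_r,0,\dots,0)$. We have $|P(s^Eu)|\lesssim s$ for small $u$ and $0<s\le1$. Hence every exponent of $P$ satisfies $\sum_{j\le r}\beta_j/2m_j\ge1$.

Let $\psi$ be supported near $0$. By (2), each derivative of $nP(n^{-E}u)$ is bounded by a polynomial in $|u|$ on the support of $\psi(n^{-E}u)$, uniformly in $n$. On that support, its real part is at least $c\sum_{j\le r}u_j^{2m_j}$, and $u_{r+1},\dots,u_d$ are bounded. Therefore
$$(\psi e^{-nP})(n^{-E}u)\quad\text{is bounded in the Schwartz space }\mathcal S.\tag{9}$$
Thus $K_n$ is bounded.

If $\xi_0$ is isolated in $\Omega$, then $r=d$. Let $Q$ be the sum of the terms of $P$ with $\sum\beta_j/2m_j=1$. Then $\operatorname{Re}Q\asymp\sum u_j^{2m_j}$ and $P=Q+o(\operatorname{Re}Q)$. This is the positive homogeneous type condition of [15].

### Case 2: all points are tame, and one is not parabolic

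**Stability and the upper bound.** The function $F=1-e^{-z}a$ is rectilinear at any point where it does not vanish. Near a zero $(0,\tau_0,\xi_0)$, put $\ell=\tau-\tau_0-\alpha\cdot(\xi-\xi_0)$. By (1) and tameness,
$$|F|\asymp|\sigma+i\ell+P(\xi-\xi_0)|\asymp\sigma+|\ell|+|P(\xi-\xi_0)|.$$
So $F$ is rectilinear there too, and (7) holds.

Analyticity gives $|\phi^{(n)}(x)|\le C^ne^{-c|x|}$. Hence the mass outside a ball of radius $C'n$ is bounded, and Hölder's inequality yields
$$K_n\lesssim1+n^{d(1-1/p)}\|\phi^{(n)}\|_p\lesssim n^{d(1-1/p)}(p-1)^{-C}.$$
Taking $p=1+1/\log n$ gives $K_n\lesssim(\log n)^C$.

**A vertex off the axes.** Let $\xi_0$ be tame, and suppose that in every frame all vertices lie on the coordinate axes. We show that $\xi_0$ is parabolic.

Let $\operatorname{ord}(v)$ be the order of vanishing of $s\mapsto P(sv)$ at $0$. In the frame with basis $e_1,\dots,e_d$, (8) gives
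$$P^*\asymp\sum_j|u_j|^{\operatorname{ord}(e_j)},\tag{10}$$
with terms of infinite order omitted. Thus $\operatorname{ord}(e_1+e_2)\ge\min(\operatorname{ord}e_1,\operatorname{ord}e_2)$. The basis is arbitrary, so the sets $\{v:\operatorname{ord}(v)\ge k\}$ form a chain of subspaces.

Choose a basis adapted to this chain, and let $M$ be the right side of (10) in that basis. Then
$$M(sv)\le C_v|s|^{\operatorname{ord}(v)}\quad(|s|<1),\qquad M(\xi+\xi')\lesssim M(\xi)+M(\xi').$$
Expanding $\xi$ in any other basis $B$ and using (10) gives $M\lesssim P_B^*$. By (C), $M\lesssim|P|\lesssim M$. The exponents are even by Lemma 7, so $\xi_0$ is parabolic.

**The lower bound.** At a nonparabolic point, some frame therefore has a vertex monomial $Q=cu^\beta$ with, say, $\beta_1,\beta_2>0$. Choose a weight with $P_w=Q$ and $w\cdot\beta=1$. Put
$$w(\theta)=w+\theta(1,-\beta_1/\beta_2,0,\dots,0).$$
If $\theta_0>0$ is small, (2) shows that for each $u$,
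$$b^n(n^{-w(\theta)}u)\to e^{-Q(u)}\qquad\text{uniformly for }0\le\theta\le\theta_0.$$

The inverse Fourier transform of $e^{-Q}$ is not supported in $\{x_1=0\}$. Otherwise $e^{-Q}$ would be a bounded polynomial in $u_1$, and hence independent of $u_1$. So it pairs nontrivially with some test function $h$ supported in a set $\{L^{-1}<|x_1|<L\}$.

Write $b^n=\hat\nu_n$ in these coordinates, so that $\|\nu_n\|=K_n$. By Parseval's formula and dominated convergence, $\int h(n^{-w(\theta)}x)\,d\nu_n(x)$ tends to that nonzero pairing, uniformly in $\theta$. Thus, for large $n$,
$$|\nu_n|\big(\{L^{-1}<n^{-w_1-\theta}|x_1|<L\}\big)\ge c'>0,\qquad0\le\theta\le\theta_0.$$
We can choose $\gtrsim\log n$ disjoint sets of this form. Hence $K_n\gtrsim\log n$.

### Case 3: some point is not tame

By Lemma 7 there is an initial form $Q=P_w$, of order $\kappa>0$, such that $\operatorname{Re}Q\ge0$ has a zero in $\mathbb R_*^d$. So $\operatorname{Re}Q$ vanishes on a curve $\gamma$ of the form (4). Note that $Q$ has no constant or linear terms.

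**Instability.** Suppose $T$ is stable for some $p<2$. Then
$$e^{-tQ(u)}=\lim_{n\to\infty}b^n\big((t/n)^{w/\kappa}u\big)$$
is bounded in $M_p$, uniformly in $t>0$. By Lemma 6, $\operatorname{Re}Q\not\equiv0$. The functions $e^{-t\operatorname{Re}Q}=|e^{-tQ/2}|^2$ are also bounded in $M_p$. Integrating against $\sigma e^{-t\sigma}dt$ shows that $\sigma+\operatorname{Re}Q$ is admissible. This contradicts Proposition 4.

**Growth.** For some $\varepsilon>0$ we can write
$$P(s^wu)=s^\kappa\big(Q(u)+s^\varepsilon Z_s(u)\big),$$
where $Z_s$ is bounded in $C^\infty$ on compact sets as $s\downarrow0$. Take $s=n^{-1/(\kappa+\varepsilon)}$ and $t=s^{-\varepsilon}$. For fixed $\chi\in C_c^\infty$ and large $n$, we have $\chi e^{-tQ}=\chi e^{Z_s}\,b^n(s^wu)$. Hence
$$\|\chi e^{-tQ}\|_{M_1}\lesssim K_n,\qquad t=n^{\varepsilon/(\kappa+\varepsilon)}.$$
If $\operatorname{Re}Q\equiv0$, Lemma 6 gives $K_n\gtrsim t^{1/2}$.

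Otherwise, take a smooth probability measure $\nu$ on a compact arc of $\gamma$, and choose $\chi=1$ on that arc. Let $k_t$ be the kernel of $m_t=|\chi e^{-tQ}|^2$. Then $\|k_t\|_1\lesssim K_n^2$. On a compact set, the sublevel set $\{\operatorname{Re}Q<\lambda\}$ has measure $O(\lambda^{1/\deg Q})$. So $\|k_t\|_\infty\lesssim\|m_t\|_1\lesssim t^{-\delta}$ for some $\delta>0$.

Splitting the last integral below at $|x|=L$ gives
$$1=\int m_t\,d\nu=\int k_t\hat\nu\,dx\lesssim t^{-\delta}L^d+L^{-1/d}K_n^2.$$
With $L=t^{\delta/2d}$ we obtain $K_n^2\gtrsim t^{\delta/2d^2}$. This completes the proof of Theorem B. ∎

## 7. Proofs of Theorem C and Corollary D

**Proof of Theorem C.** Suppose $P$ has the stated form. Remove the drift and substitute $\xi_j=t^{-1/2m_j}u_j$. The functions $e^{-tP}$, $0<t\le1$, then form a bounded subset of $\mathcal S(\mathbb R^r)$. This proves well-posedness.

Conversely, after adding a constant we may assume that $P$ is stable on $L^1$ and that $U=\operatorname{Re}P\ge1$. After removing an imaginary affine function, we may also assume $\operatorname{Im}P=O(|\xi|^2)$ at $0$.

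The functions $e^{-tU}=|e^{-tP/2}|^2$ are bounded in $M_1$, so $\sigma+U$ is admissible. By Proposition 5 it satisfies (N). Taking $w_0$ large shows that $U$ satisfies (N), and hence (C).

Let $cu^\beta$ be a vertex monomial of $U$ in any frame. It is nonnegative, so $c>0$ and $\beta$ is even. By rescaling and (M1), $e^{-cu^\beta}$ belongs to $M_1$, so it is uniformly continuous. This is impossible if $\beta_1,\beta_2>0$: the function equals $1$ at $(0,L,1,\dots,1)$, but tends to $0$ at $(\varepsilon,L,1,\dots,1)$ as $L\to\infty$. Hence all vertices lie on the axes.

Let $\deg(v)$ be the largest $k$ with $\partial_v^kU\not\equiv0$. In a frame with basis $e_j$, the Newton polyhedron of $U$ is the convex hull of $0$ and the points at distance $\deg(e_j)$ along the $j$th axes. Consequently
$$U^*\asymp1+\sum_j|u_j|^{\deg(e_j)},\qquad \deg(e_1+e_2)\le\max(\deg e_1,\deg e_2).$$
So the sets $\{v:\deg(v)\le k\}$ form a chain of subspaces. Choose a basis adapted to it, with origin $0$, and put $M=1+\sum|u_j|^{\deg(e_j)}$.

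We have $M(sv)\le C_v(1+|s|^{\deg(v)})$ and $M(\xi+\xi')\lesssim M(\xi)+M(\xi')$. Thus $M\lesssim U_B^*$ in every frame, and (C) gives $U\asymp M$. Label the nonzero degrees $2m_1,\dots,2m_r$. By scaling, the weighted principal part of $U$ is comparable to $\sum_{j\le r}u_j^{2m_j}$.

Finally, let $cu^\beta$ be a vertex monomial of $P$ in this frame. The functions $e^{-tcu^\beta}$ are bounded in $M_1$, by rescaling. If $c$ were purely imaginary, then $|\beta|\ge2$, contrary to Lemma 6. So $P$ and $U$ have the same Newton polyhedron, and $P$ has the stated form. ∎

**Proof of Corollary D.** For $h\in\mathcal S$, comparison with an integral gives
$$\big\|n^{-\mu}h\big(n^{-E^\top}(\cdot-n\alpha)\big)\big\|_{\ell^p}\lesssim n^{-\mu(1-1/p)}\sup_x(1+|x|)^{d+1}|h(x)|,\qquad1\le p\le\infty.\tag{11}$$
So asymptotic self-similarity, with $p=1$ and $f=\delta_0$, implies stability.

Conversely, suppose $T$ is stable on $\ell^1$. By Theorem B, the point $0$ is parabolic with $r=d$. Take $E$ and $Q$ from Case 1, and define $H$ by $\hat H=e^{-Q}$. Let $\psi$ be a cutoff with small support, equal to $1$ near $0$.

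For finitely supported $f$, Fourier inversion gives
$$T^nf(x)=n^{-\mu}H_n\big(n^{-E^\top}(x-n\alpha)\big)+r_n(x),\qquad \hat H_n(\xi)=(\psi\hat fe^{-nP})(n^{-E}\xi),$$
where $\|r_n\|_1$ decays exponentially. By (9), $\hat H_n$ is bounded in $\mathcal S$. It converges pointwise to $\hat f(0)e^{-Q}$, so it converges in $\mathcal S$. Now (11) proves the limit for these $f$. It also gives $\|\phi^{(n)}\|_p\lesssim n^{-\mu(1-1/p)}$, so the limit extends to all $f\in\ell^1$ by density.

A first-order difference multiplies $\hat H_n$ by a factor $e^{iy\cdot n^{-E}\xi}-1$, with $y\in\mathbb Z^d$ fixed. This factor is $n^{-1/2m}$ times a function whose derivatives are polynomially bounded, uniformly in $n$. Applying (11) after $k$ such multiplications gives the last assertion. ∎
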